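\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
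\newcommand{\sH}{\mathsf H}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\tor}{\mathrm{tor}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Mp}{\mathrm{Mp}}\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\HT}{\mathrm{HT}}\newcommand{\ch}{\mathrm{ch}}

\title{An explicit reciprocity law for the $\GSp_6$ Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove an explicit reciprocity law for the Euler system of pushed-forward Eisenstein classes on Siegel sixfolds, whose norm relations are due to Cauchi--Rodrigues Jacinto and Shah. For weights with $k=\lambda_1-\lambda_2-\lambda_3\ge4$, the dual exponential of the bottom class at the edge of the critical range is the Pollack--Shah integral for the spinor $L$-value at $k/2$. For $k\ge9$ we deduce that an ordinary representation has a non-zero Euler system as soon as it has the Fourier coefficient to which that integral unfolds. The Hodge--Tate period map reduces the reciprocity law to a computation with a logarithmic form on a flag variety.
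\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Euler system bounds a Selmer group only if it is non-zero. Non-vanishing is normally obtained from an explicit reciprocity law, which expresses the dual exponential of the bottom class through a critical $L$-value. Such laws were proved for modular forms in \cite{Kat04}, for Rankin--Selberg convolutions in \cite{KLZ17}, and for the $\GSp_4$ Euler system of \cite{LSZ22} in \cite{LZ20}.

For the spin representation of $\GSp_6$, the relevant classes are pushforwards of Eisenstein classes from a threefold to the Siegel sixfold. Cauchi and Rodrigues Jacinto \cite{CRJ20} proved their vertical norm relations and S.~W.~A.~Shah \cite{Sha24} proved the horizontal ones. Their complex regulator is studied in \cite{BCLR22}. Both \cite{CRJ20} and \cite{Sha24} leave open a reciprocity law relating the classes to the spinor $L$-function, and with it the question of whether the Euler system is ever non-zero. The method of \cite{KLZ17,LZ20} would require a syntomic regulator formula and a $p$-adic $L$-function in families. There is also an automorphic difficulty. The integral of Pollack and S.~Shah \cite{PS18} unfolds to a non-unique model, and it was not known to be non-zero on the vectors that cohomology prescribes at $\infty$ and at $p$.

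This article proves a reciprocity law and the non-vanishing, for weights with $\lambda_1$ sufficiently larger than $\lambda_2+\lambda_3$.

\subsection{Main result}
Fix a prime $p$, an isomorphism $\overline\Q_p\simeq\C$, and a weight $\lambda=(\lambda_1\ge\lambda_2\ge\lambda_3\ge0)$ with
\[k:=\lambda_1-\lambda_2-\lambda_3\ge4.\]
Let $\Pi$ be a cuspidal automorphic representation of $\GSp_6(\A)$ with central character of finite order. Assume:
\begin{itemize}
\item[(H1)] $\Pi_\infty$ is the discrete series of weight $\lambda$ and Hodge type $(3,3)$;
\item[(H2)] $\Pi_p$ is unramified, tempered and ordinary for the Borel subgroup;
\item[(H3)] the Hecke eigenvalues of $\Pi$ occur only in degree $6$ in the compactly supported cohomology of weight $\lambda$ of Siegel sixfolds.
\end{itemize}
Let $V_\Pi$ be the dual of the $\Pi_f$-multiplicity space in this cohomology, twisted as in \S\ref{coeff}. The twist corresponds to the rightmost critical point $s=k/2$ of $L(s,\Pi,\mathrm{Spin})$. If $\Pi$ has a Steinberg component, the semisimplification of $V_\Pi$ is described in terms of the spin representation in \cite{KS23}.

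For a real \'etale quadratic algebra $F$, let $H\subset\GSp_6$ be the group of elements of $\GL_2(\Q\times F)$ with rational determinant. The case $F=\Q\times\Q$ is that of \cite{CRJ20,Sha24}. The construction of \cite{CRJ20} gives a class $z(\varphi,\Phi,b)\in H^1(\Q,V_\Pi)$. It depends on an ordinary vector $\varphi\in\Pi_f$, a Schwartz function $\Phi$ and a branching vector $b$. It is a universal norm in the $p$-cyclotomic tower, and \cite{Sha24} gives its horizontal norm relations at the good primes that split in $F$.

\begin{theoremx}[Theorem \ref{autERL}]\label{thmA}
The coherent cohomology of $\Pi$ determines a vector $\eta_\Pi\in(V_\Pi^\vee\otimes\C_p)^{G_{\Q_p}}$ such that, for all large $n$,
\[
\langle\exp^*z(\varphi,\Phi,b),\eta_\Pi\rangle
=\frac{\kappa}{\tilde\alpha^{\,n}\,\mathrm{vol}_n}\int_{H(\Q)\R_{>0}\backslash H(\A)}(\varphi_b\boxtimes\cE(\Phi))(h\tau^n)\,dh .
\]
Here $\kappa\ne0$ is independent of $(\Pi,\varphi,\Phi,b)$, the cusp form $\varphi_b$ lies in the minimal $K$-type of $\Pi$, and $\cE(\Phi)$ is the holomorphic Eisenstein series of weight $k$. The element $\tau$ defines the ordinary Hecke operator at $p$, whose eigenvalue on $\varphi_b\boxtimes\cE(\Phi)$ is $\tilde\alpha$, and $\mathrm{vol}_n$ is the volume of the $n$-th level group of $H$.
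\end{theoremx}

For $\Pi$ with trivial central character, the integral is $L^S(k/2,\Pi,\mathrm{Spin})$ times an integral over the bad places $S$ \cite[Theorem 1.1]{PS18}. It unfolds to the Fourier coefficient $\Lambda_F$ of type $(4\,2)$ attached to $F$.

\begin{theoremx}[Theorem \ref{nonvan}]\label{thmB}
Suppose $k\ge9$. The following are equivalent.
\begin{enumerate}
\item $\Lambda_F$ is non-zero on $\Pi$ for some real $F$.
\item $\langle\exp^*z(\varphi,\Phi,b),\eta_\Pi\rangle\ne0$ for some real $F$ and some $(\varphi,\Phi,b)$.
\end{enumerate}
When they hold, the Euler system is non-zero and its bottom class is not de Rham at $p$.
\end{theoremx}

\begin{remark}
Condition (1) is of the kind assumed in \cite{PS18,BCLR22}; we do not know that it always holds. The algebra in (2) may differ from that in (1). For a prescribed $F$, such as $\Q\times\Q$, Theorem \ref{nonvan} gives a sufficient condition. We do not treat the other critical points or the weights with $k<4$, and we do not evaluate the integral over $S$.
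\end{remark}

\subsection{Our approach}
In the geometric range, the classes are defined by a polynomial $H$-invariant section on a flag variety. At the edge of the critical range this section acquires a simple pole. Once a Hodge--Tate filtration is fixed, it becomes a differential form
\begin{equation}\label{introform}
b\cdot d\log(z-x_1)\wedge dx_1\wedge dx_2\wedge dx_3
\end{equation}
on a four-dimensional affine space. The Poincar\'e lemma turns invariant closed forms into cohomology classes. The $dx_i$ give the Hodge--Tate extensions, and these convert the \'etale trace into the trace of Serre duality. The logarithmic factor gives the logarithm of the cyclotomic character, whose coefficient is the dual exponential.

Computing $\exp^*$ directly by cocycles goes back to Kato and Colmez \cite{Kat04,Col04}, and was recently used on modular curves in \cite{BSV26}. Those arguments rely on $q$-expansions, which are unavailable for our classes in coherent $H^3$. We instead obtain Eichler--Shimura maps from the flag variety, in the spirit of \cite{Fal87,AIS15,RC23}, and we use a Hecke operator to impose supports, as in \cite{BP21}. The open orbit formalism is that of \cite{Loe21}.

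\subsection{Outline}
Part 1 defines the classes and reduces Theorems \ref{thmA} and \ref{thmB} to Theorem \ref{ERL} and Propositions \ref{arch}--\ref{openorbit}. Part 2 proves the former in \S\S\ref{HTsec}--\ref{ERLsec} and the latter in \S\S\ref{archsec}--\ref{psec}.

\part{Statements of results}

\section{General notation}

We extend coefficients to a finite extension of $\Q_p$ without changing notation. We write $S_\mu$ for the Schur functor of highest weight $\mu$ and $\chi$ for the cyclotomic character.

\subsection{Groups and flags}
Let $F=\Q[\sqrt d]$ with $d>0$, let $E=\Q\times F$, and let $E^0\subset E$ be the trace zero part. Give $V=Ee\oplus Ef$ the symplectic form $\Tr_{E/\Q}\det$. Write $V=V_1\oplus V'$ according to $E=\Q\times F$, and let $e_1,f_1$ be the components of $e,f$ in $V_1$. Put
\[G=\GSp(V),\qquad G_1=\GL(V_1),\qquad\tilde G=G\times G_1,\qquad H=G\cap\GL_E(V).\]
We embed $H$ in $\tilde G$ by $h\mapsto(h,h|_{V_1})$. Let $\nu$ be the similitude of $G$ and $Z\subset H$ the scalars.

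Let $\Fl$ be the variety of Lagrangians $W\subset V$, and let $\widetilde\Fl=\Fl\times\PP(V_1)$, with points $(W,t)$. The $E$-stable Lagrangians form a threefold $\Fl_H$, which we embed in $\widetilde\Fl$ by $t=W\cap V_1$. Let $\cB$ be the variety of flags $y=(L\subset W')$ with $L$ a line and $W'$ a Lagrangian, and let $\tilde\cB=\cB\times\PP(V_1)$, with points $(y,z)$. Our base points are
\[W_0=Ef,\quad t_0=\Q f_1,\quad L_0=\Q f,\quad y_0=(L_0\subset L_0\oplus E^0e),\quad\tilde y_0=(y_0,\Q(e_1+f_1)).\]

\begin{lemma}\label{stab}
The stabilizer of $y_0$ in $H$ is $Z\cdot\{a(s)\}$, where $a(s)$ multiplies $Ee$ by the scalar $s$ and fixes $Ef$. The stabilizer of $\tilde y_0$ is $Z$. Both orbits are open.
\end{lemma}
\begin{proof}
If $h$ fixes $L_0$, then $hf=s'f$ and $he=se+xf$ with $s,s'$ scalars. It fixes $y_0$ when $xE^0$ consists of scalars, which forces $x=0$. It fixes $\Q(e_1+f_1)$ when $s=s'$. Finally $\dim H=10$ and $\dim\cB=8$.
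\end{proof}

\subsection{Levels}
Choose a self-dual lattice in $V\otimes\Q_p$ that contains $f$ as a primitive vector and is adapted to
\[V=\Q f\oplus E^0e\oplus E^0f\oplus\Q e.\]
With the basis $e_1,f_1$ of $V_1$, it defines congruences on $\tilde G$, $\widetilde\Fl$ and $\tilde\cB$. Let $\tau_G$ act on the four summands by $1,p,p^2,p^3$, and let $\tau'$ act by $1,p,p,p^2$. Let $\tau_1$ fix $e_1+f_1$ and multiply $f_1$ by $p$. Put $\tau=(\tau_G,\tau_1)$. The unipotent subgroup $N\subset\tilde G$ contracted by $\tau$ is opposite to the stabilizer of $\tilde y_0$.

Let $\tilde K=K\times K_1$ be the principal congruence subgroup of level $p^r$, and put $H_n=H(\Q_p)\cap\tilde K\cap\tau^n\tilde K\tau^{-n}$. We always take $r$ large. In particular we assume that the closed polydisc
\[\Delta=\{\tilde y\in\tilde\cB:\tilde y\equiv\tilde y_0\bmod p^{r-1}\}\]
lies in the open $H$-orbit.

\begin{lemma}\label{levels}
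For large $r$ and $n$, the following hold.
\begin{enumerate}
\item[(a)] $H_n$ is transitive on $\tau^n\tilde K\tilde y_0$. Conjugation by $\tau^{-n}$ gives a bijection $H_n/H_{n+1}\to\tilde K/(\tilde K\cap\tau\tilde K\tau^{-1})$.
\item[(b)] Each element of $\tau^{-n}H_n\tau^n$ is congruent modulo $p^n$ to an element of $Z(\Z_p)N(\Z_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $H/Z\to\tilde\cB$ is an open immersion. So there is $n_0$ such that, for large $j$, each $\Q_p$-point congruent to $\tilde y_0$ modulo $p^j$ is $h\tilde y_0$ with $h\equiv1\bmod p^{j-n_0}$. For points of $\tau^n\tilde K\tilde y_0$ we can take $j=r+n$, so $h\equiv1$ modulo both $p^r$ and $p^n$. Its Iwahori factorization is $h=uq$, where $u\in\tau^n(N\cap\tilde K)\tau^{-n}$ and $q$ fixes $\tilde y_0$ and satisfies the same congruences. Conjugation by $\tau^{-n}$ preserves these congruences for $q$. Thus $h\in H_n$, which gives (a). Every element of $H_n$ is a unit scalar times such an $h$, which gives (b).
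\end{proof}

Fix neat levels away from $p$. Let $X$, $X_1$ and $Y_n$ be the Shimura varieties of $G$, $G_1$ and $H$ with levels $K$, $K_1$ and $H_n$ at $p$. Translation by $\tau^n$ gives $\iota_n:Y_n\to X\times X_1$, whose first component is finite. We use smooth toroidal compactifications, with boundary $D$.

\subsection{Coefficients}\label{coeff}
Representations give local systems, with $V$ giving the Tate module and $\nu$ giving $\Q_p(1)$. We use the same letter for a representation and for a lattice in it that is stable under the integral group scheme. Let $V_\lambda$ be the irreducible representation of $G$ with highest weight $\lambda$ and central character $x^{6-k}$. Put
\[\cV=V_\lambda\boxtimes(\Sym^{k-2}V_1\otimes\det),\qquad
\cK=S_{(\lambda_2+3,\lambda_3+3,-\lambda_1)}(V/W),\qquad\tilde\cK=\cK\boxtimes(V_1/t)^k.\]
The last two are equivariant bundles on $\Fl$ and $\widetilde\Fl$. The same letters denote the automorphic bundles, with $V/W$ giving the Hodge bundle. On $\Fl_H$ put $\omega_H=\det(V/W)^2$, so that $\omega_H(-D)=\Omega^3$ on $Y_n^\tor$. The space of \emph{branching vectors} is
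\[\mathsf B=\Hom_H(\tilde\cK|_{\Fl_H},\omega_H).\]

Write $M^*=M^\vee\otimes\nu^3$. Let $\sigma$ be the bundle on $\tilde\cB$ whose fibre at a point is the irreducible subrepresentation of $\cV$ for the stabilizer of that point. Then $\cV^*=H^0(\tilde\cB,\sigma^*)$, and $Z$ acts trivially on $\sigma^*$.

We rescale the actions of $\tau_G,\tau',\tau_1$ on the factors of $\cV$ so that they fix $\sigma_{\tilde y_0}$. They then preserve the lattices. We rescale their actions on $\tilde\cK$ by the same scalars. Let $U,U',U_1$ be the resulting double coset operators.

\section{The Euler system}

Let $\Phi=\Phi^p\otimes\ch(e_1+f_1+p^r\Z_p^2)$ be an integer-valued Schwartz function on $V_1\otimes\A_f$. Assume that at some auxiliary prime $\ell\nmid6p$ its component is $\ell^2\ch(\Z_\ell^2)-\ch(\ell^{-1}\Z_\ell^2)$. Siegel units then define a measure on $\Z_p^2$, whose $(k-2)$-th moment is an integral class
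\[\Eis(\Phi)\in H^1(X_1,\Sym^{k-2}V_1(1)).\]
We use the following facts from \cite{Kin15} and \cite[\S7]{LSZ22}. The class is equivariant in $\Phi$, and the distribution relation gives $U_1\Eis(\Phi)=\Eis(\Phi)$. Up to a non-zero constant, it realizes Beilinson's Eisenstein symbol, and its residues at the cusps are the constant terms of the weight $k$ form
\[\cE(\Phi)=\sum_{(u,v)\in\Q^2\setminus0}\hat\Phi(u,v)(u\zeta+v)^{-k},\qquad\mathrm{Im}\,\zeta>0.\]
Here $\hat\Phi$ is the symplectic Fourier transform. We also have $U_1\cE(\Phi)=\cE(\Phi)$.

Let $v\in\cV^*$ be an integral $N$-invariant vector. By Lemma \ref{levels}(b), it defines a map $\Sym^{k-2}V_1(1)\to V_\lambda^\vee(3)$ modulo $p^n$ on $Y_n$. Apply this map to $\Eis(\Phi)$ and push forward to $X$. This gives
\[z_n\in H^7(X_{\Z[1/S]},V_\lambda^\vee/p^n(6)).\]
By Lemma \ref{levels}(a), the pullback by $\iota_n$ of the covering that defines $U\boxtimes U_1$ is $Y_{n+1}\to Y_n$. As $v\circ\tau=v$, we get $z_{n+1}\equiv U^tz_n\bmod p^n$, where $U^t$ is the transpose of $U$. With $e_{\rm ord}=\lim(U^t)^{j!}$, we can therefore define
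\[z(\Phi,v)=\lim_n\,(U^t)^{-n}e_{\rm ord}z_n\in H^7(X_{\Z[1/S]},V_\lambda^\vee(6)).\]

\begin{remark}
This is the construction of \cite{CRJ20,Loe21}, at principal level and twisted into the critical range. Indeed, $z_n$ is also the pushforward from the covering of $Y_n$ on which $e_1+f_1$ is fixed modulo $p^{r+n}$. That covering is a scheme over $\Q(\mu_{p^n})$, and the Eisenstein class on it is a twisted Siegel unit modulo $p^n$. The same norm relation then lifts $z(\Phi,v)$ to Iwasawa cohomology. Away from $S$ the construction is a Mackey pushforward, so the local result \cite[Theorem B]{Sha24} applies at each prime split in $F$. The proofs below concern only the bottom class.
\end{remark}

\section{Reciprocity and non-vanishing}

\subsection{The law in coherent cohomology}
View the Shimura varieties as adic spaces over $\Q_p$. For a flat sheaf $M$ of $\cO^+$-modules put
\[\sH^i_c(X,M)=\Q\otimes\varprojlim_mH^i_c(X_{\text{\'et}},M/p^m),\]
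and define $\sH^i$ similarly. Compact supports are computed by extension by zero to any compactification \cite{Hub96}. Cup product and trace pair $z(\Phi,v)$ with $\sH^6_c(X,V_\lambda\otimes\cO^+)$, with values in $H^1(\Q_p,\C_p)=\Q_p\log\chi$. In Part 2 we define a Hecke-equivariant map
\[\HT:H^3(X^\tor,\cK(-D))\to\sH^6_c(X,V_\lambda\otimes\cO^+)\]
and an isomorphism $b\mapsto v_b$ from $\mathsf B$ to $(\cV^*)^N$.

Let $\eta\in H^3(X^\tor,\cK(-D))$ satisfy $U\eta=\alpha\eta$ and $U'\eta=\alpha'\eta$, with $\alpha$ and $\alpha'$ $p$-adic units. Using the trace of Serre duality, put
\[P(\eta,\Phi,b)=\alpha^{-n}\,\Tr_{Y_n}\,b\big(\tau^n(\eta\boxtimes\cE(\Phi))\big).\]
By Lemma \ref{levels}(a), this is independent of large $n$.

\begin{theorem}\label{ERL}
There is a constant $\kappa_0\ne0$, depending only on $\lambda$, $F$ and $p$, such that
\[\langle z(\Phi,v_b),\HT(\eta)\rangle=\kappa_0\,P(\eta,\Phi,b)\log\chi .\]
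\end{theorem}

\subsection{The law for $\Pi$}
A tempered unramified principal series of $G(\Q_p)$ is irreducible. By (H2) we may therefore realize $\Pi_p$, through its ordinary refinement, as the space of locally constant sections of a bundle on $\cB(\Q_p)$. The fibre is a unitary principal series $\rho$ of the Levi subgroup, tensored with half-densities. A $K$-invariant section supported on $Ky_0$ is an eigenvector for $U$ and $U'$, with eigenvalues given by the action on the fibre at $y_0$. These are units. We call $\varphi\in\Pi_f$ \emph{ordinary} if its component at $p$ has this form.

By \cite{Har90,BHR94}, the minimal $K$-type of $\Pi_\infty$ attaches to $\varphi$ a harmonic form and so a class $\eta(\varphi)\in H^3(X^\tor,\cK(-D))$. This is equivariant after twisting $\Pi_f$ by a power of $\|\nu\|$. With the same twist, put
\[V_\Pi=\Hom_{G(\A_f)}\big(\Pi_f,\varinjlim H^6_c(X_{\overline\Q},V_\lambda)\big)^\vee .\]
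The map $\varphi\mapsto\HT(\eta(\varphi))$, restricted to $X_{\C_p}$, is a vector $\eta_\Pi\in(V_\Pi^\vee\otimes\C_p)^{G_{\Q_p}}$. We do not need to compare it with Faltings' Hodge--Tate decomposition.

By (H3), some Hecke operator $T$ acts as $1$ on the $\Pi$-quotient and kills $H^7(X_{\overline\Q},V_\lambda^\vee)\otimes\Q$. The Hochschild--Serre spectral sequence sends $Tz(\Phi,v_b)$ to a class in $H^1(\Q,H^6)$. The vector $\varphi$ projects this to
\[z(\varphi,\Phi,b)\in H^1(\Q,V_\Pi).\]
Let $\varphi_b\in\Pi$ be the cusp form obtained by evaluating the harmonic form on $b$ and on the antiholomorphic tangent space of $Y_n$.

\begin{theorem}\label{autERL}
Theorem \ref{thmA} holds for every ordinary $\varphi$.
\end{theorem}
\begin{proof}
The image of a class $x\in H^1(\Q_p,V_\Pi)$ in $H^1(\Q_p,V_\Pi\otimes B^+_{\rm dR})$ is $\exp^*(x)\log\chi$ \cite[II.1.4]{Kat93}. So the left side of Theorem \ref{ERL} is $\pm\langle\exp^*z(\varphi,\Phi,b),\eta_\Pi\rangle\log\chi$. The trace of Serre duality is given by integrating rapidly decreasing forms \cite{Har90}. So $P(\eta(\varphi),\Phi,b)$ is a fixed non-zero multiple of the stated expression.
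\end{proof}

\subsection{Non-vanishing}
Let $R\subset G$ be the stabilizer of $\Q e_1\subset Ee$. Its unipotent radical $U_R$ is generated by two subgroups. The first is the Heisenberg radical $U_{\rm Kl}$ of the stabilizer of $\Q e_1$; modulo its centre, its elements are $u(w)$ with $w\in V'$. The second consists of the symmetric maps $Ff\to Fe$. Such a map is multiplication by an element of $F$ plus a rational multiple $q$ of conjugation. For the standard character $\psi$ of $\Q\backslash\A$, put
\[\psi_F(u)=\psi(\langle w,e-e_1\rangle+q),\qquad\Lambda_F(\phi)=\int_{U_R(\Q)\backslash U_R(\A)}\phi(u)\psi_F^{-1}(u)\,du .\]

Let $\cI$ be the unnormalized induction to $G_1(\A)$, from the stabilizer of $\Q e_1$, of $|a/d|^{k/2}$ times a character of finite order. Choose that character so that the projection of $\cE(\Phi)$ to the central character inverse to that of $\Pi$ is the Eisenstein series of a vector $\xi_\infty\otimes\xi_\Phi\in\cI$. Here $\xi_\infty$ is the holomorphic vector of weight $k$. For $\phi\in\Pi$ and $\xi\in\cI$, let $I(\phi,\xi)$ be the integral over $H(\Q)Z(\A)\backslash H(\A)$ of $\phi$ against the Eisenstein series of $\xi$.

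The finite components of $\cI$ are irreducible, and $\Phi\mapsto\xi_\Phi$ is surjective on all Schwartz functions. At $p$ it factors through integration of $\Phi_p$ over the scalars. This identifies $\cI_p$ with a space of sections on $\PP(V_1)$, induced with exponent $1-k/2$. We use this model to view $\Pi_p\otimes\cI_p$ as a space of sections on $\tilde\cB(\Q_p)$.

For $O\subset\cB(\Q_p)$ open, let $\Pi(O)$ be the space of smooth vectors supported in $O$ at $p$. Let $O_R$ be the open $R$-orbit.

\begin{proposition}\label{arch}
Let $\varphi_{b,\infty}$ be the archimedean component of $\varphi_b$. A non-zero continuous $H(\R)$-invariant form on $\Pi_\infty\hat\otimes\,\cI_\infty$ is non-zero on $\varphi_{b,\infty}\otimes\xi_\infty$ for some $b\in\mathsf B$.
\end{proposition}

\begin{proposition}\label{bigcell}
If $\Lambda_F\ne0$ on $\Pi$ for some real $F$, then $\Lambda_{F'}\ne0$ on $\Pi(O_R)$ for some real $F'$.
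\end{proposition}

\begin{proposition}\label{openorbit}
If $k\ge9$ and $\Lambda_F\ne0$ on $\Pi(O_R)$, then $I$ is non-zero on a vector whose component at $p$ is supported in $H(\Q_p)\tilde y_0$.
\end{proposition}

\begin{theorem}\label{nonvan}
Let $k\ge9$. If $\Lambda_F\ne0$ on $\Pi(O_R)$, then $\langle\exp^*z(\varphi,\Phi,b),\eta_\Pi\rangle\ne0$ for this $F$ and some $(\varphi,\Phi,b)$. Theorem \ref{thmB} holds.
\end{theorem}
\begin{proof}
By Propositions \ref{openorbit} and \ref{arch}, we can fix $b$, $\varphi^p$ and $\Phi^p$ so that $I$ is non-zero on sections supported in $H(\Q_p)\tilde y_0$. Modifying $\Phi$ at a good auxiliary prime $\ell$ multiplies $\xi_\Phi$ by $\ell^2-\epsilon\ell^{2-k}$ with $|\epsilon|=1$, which is non-zero.

An invariant form on these sections is $s\mapsto\int_{H(\Q_p)/Z(\Q_p)}\beta(h^{-1}s(h\tilde y_0))\,dh$, for a linear form $\beta$ on $\rho$. Choose $s_0$ with $\beta(s_0)\ne0$. For large $r$ there is a $K$-invariant section $\varphi_p$ supported on $Ky_0$ with value $s_0$ at $y_0$. By Lemma \ref{levels}(a), the section $\tau^n(\varphi_p\otimes\xi_{\Phi_p})$ is $H_n$-invariant and supported on $H_n\tilde y_0$. Its value at $\tilde y_0$ is a non-zero multiple of $s_0$. So the integral in Theorem \ref{thmA} is non-zero.

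With Proposition \ref{bigcell}, this proves that (1) implies (2). The converse follows from the unfolding (\ref{unfold}) below.
\end{proof}

\part{Proofs}

\section{Hodge--Tate classes}\label{HTsec}

\subsection{Sheaves from the flag variety}
At infinite level there is a Hodge--Tate period map to $\Fl$, which is Hecke- and Galois-equivariant \cite{Sch15}. It pulls $W$ back to $\mathrm{Lie}\otimes\hat\cO(1)$ and $V/W$ back to the Hodge bundle. For $H$ it takes values in $\Fl_H$.

Let $\Omega\subset\Fl$ be a $K$-stable open set and $X_\Omega\subset X$ the corresponding open set. A sheaf of $\cO^+/p^m$-modules on $\Omega$ with a smooth $K$-action pulls back and descends to an \'etale sheaf on $X_\Omega$. This operation is exact on flat modules. It commutes with tensor products, Hecke translations and the maps $\iota_n$. We omit it from the notation.

The cokernel of the integral Hodge--Tate map is killed by $p$ \cite{Far11}. So the lattice $\cK^+$ pulled back from $\Fl$ is commensurable, uniformly on $X$, with a lattice in the canonical extension of $\cK$. A bounded section of $\cK(-D)$ vanishes modulo $p^m$ near $D$. We obtain a Hecke-equivariant map
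\begin{equation}\label{cohtoet}
H^i(X^\tor,\cK(-D))\to\sH^i_c(X,\cK^+),
\end{equation}
and likewise on $Y_n$, compatibly with pullback.

The primitive comparison theorem \cite[Theorem 3.13]{Sch13b} says that $R\Gamma_c(X_{\C_p},M)\otimes\cO_{\C_p}\to R\Gamma_c(X_{\C_p},M\otimes\cO^+)$ is an almost isomorphism for local systems $M$ of $\Z/p^m$-modules. Tate's normalized traces \cite{Tat67} give compatible maps $H^1(\Q_p,\cO_{\C_p}/p^m)\to\Z/p^m$ that send $\log\chi$ to a fixed non-zero element of $\Z_p$. Composing these with $p$ times the geometric trace gives
\[\int_{Y_n}:H^7_c(Y_n,\cO^+/p^m(3))\to\Z/p^m,\qquad\int_X:H^{13}_c(X,\cO^+/p^m(6))\to\Z/p^m .\]
They satisfy the projection formula. No constant in their definition depends on $m$ or $n$.

\subsection{The map $\HT$}\label{defHT}
Fix a flag $L\subset W$, and let $P'\subset P$ be the stabilizers of the flag and of $W$. The Lagrangians $W'$ with $W'\cap W=L$ form an affine space $\mathbf A\subset\cB$ under $\Sym^2(W/L)\otimes\nu^{-1}$. On it we have $W'/L=(W/L)^\vee\otimes\nu$. Up to powers of $\nu$, the $G$-factor of $\sigma$ is $L^{\lambda_1}\otimes S_{(\lambda_2,\lambda_3)}(W'/L)$. Its dual therefore restricts to $\Omega^3_{\mathbf A}\otimes\cS$, where
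\[\cS=L^{-\lambda_1}\otimes S_{(\lambda_2+3,\lambda_3+3)}(W/L).\]
As $L$ varies, $\cS$ is a bundle on $\PP(W)$. By Bott's theorem it has no higher cohomology and $H^0(\cS)=\cK^\vee$; the power of $\nu$ is checked on the centre. We give $\cS$ the lattice that is the image of the lattice of $\cK^\vee$.

The polynomial forms on $\mathbf A$ of bounded total degree resolve the constants. Restriction of sections maps $V_\lambda^\vee$ to the last term of this resolution tensored with $\cS$. This defines
\[c\in\Ext^3_{P'}(V_\lambda^\vee,\cS)=\Ext^3_P(V_\lambda^\vee,\cK^\vee)=\Ext^3_P(\cK,V_\lambda).\]
A multiple of $c$ is represented by an exact sequence of lattices, and so by an exact sequence of equivariant bundles on $\Fl$. Define $\HT$ to be (\ref{cohtoet}) followed by cup product with $c$. It is Hecke-equivariant because $c$ is $G$-equivariant.

For $G_1$, the same construction on the affine line $\{z\ne t\}$ gives a class $c_1\in\Ext^1((V_1/t)^k,\Sym^{k-2}V_1\otimes\det)$. On $\tilde{\mathbf A}=\mathbf A\times\{z\ne t\}$ we have
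\[\sigma^*=\Omega^4_{\tilde{\mathbf A}}\otimes\tilde\cS,\qquad\tilde\cS=\cS\otimes(V_1/t)^{-k}\otimes\nu^3 .\]
Its de Rham complex gives $\tilde c=\pm c\boxtimes c_1\in\Ext^4(\cV^*,\tilde\cK^*)$.

\subsection{Three comparisons}
On $\Fl_H$ put $\mathfrak n=\Hom_E(V/W,W)$, so that $\det\mathfrak n=\omega_H^{-1}\otimes\nu^3$. The sequence $0\to W\to V\to V/W\to0$ has a class in $H^1(\mathfrak n)$. Let $c_H\in H^3(\det\mathfrak n)$ be its third exterior power.

On the disc $\{t\equiv t_0\bmod p^r\}$, the bundle $\Hom(V_1/t,t)$ has a standard generator. The group $K_1$ multiplies it by a cocycle with values in $1+p\cO^+$. Let $\theta\in H^1(\cO^+)$ be the logarithm of this cocycle.

\begin{lemma}\label{compare}
\begin{enumerate}
\item[(a)] In $\sH^1(X_1,\Sym^{k-2}V_1(1)\otimes\cO^+)$, the class $\Eis(\Phi)$ is a fixed non-zero multiple of $c_1\cup\cE(\Phi)$.
\item[(b)] On the part of $X_1$ above this disc, $\theta=\pm\log\chi$ in $\sH^1(\cO^+)$.
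\item[(c)] For $\beta\in H^3(Y_n^\tor,\Omega^3)$, the \'etale trace of $\beta\cup c_H$ is a non-zero constant times the Serre trace of $\beta$. The constant is independent of the level.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two known facts. On a smooth log compactification over $\Q_p$, the derived pushforward of $\hat\cO(j)$ from the pro-Kummer-\'etale site has cohomology $\Omega^j_{\log}$ in degree $j$, $\Omega^j_{\log}\cdot\log\chi$ in degree $j+1$, and no other \cite{Sch13a,DLLZ23}. Also, the Kodaira--Spencer isomorphism identifies the Hodge--Tate extension with Faltings' extension, up to sign \cite{Fal87,RC23,RC22}. An identity with coefficients in $\hat\cO$ on a quasi-compact space gives one in $\sH^*$.

(a) The Hodge--Tate filtration on $\Sym^{k-2}V_1(1)\otimes\hat\cO$ has graded pieces $\omega^{k-2-2i}\otimes\hat\cO(i+1)$. Those with $i>0$ have no cohomology on the curve $X_1^\tor$. So $H^1$ is the space $H^0(\omega^{k-2}\otimes\Omega^1_{\log})$ of forms of weight $k$. The projection of $c_1$ to the piece $i=0$ is the Hodge--Tate extension. Hence $\Eis(\Phi)=c_1\cup\cE'$ for a unique form $\cE'$. The Kummer class of a parameter $q$ at a cusp corresponds to $d\log q$, so the constant terms of $\cE'$ are the residues of $\Eis(\Phi)$. Thus $\cE'$ differs from a fixed multiple of $\cE(\Phi)$ by a cusp form. That cusp form has Eisenstein Hecke eigenvalues, so it is zero.

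(b) The preimage $B\subset X_1^\tor$ of the disc is quasi-compact and contains no component, so it is affinoid. Thus $\theta=g\log\chi$ with $g\in\cO(B)$. At a classical point, the fibre of $\Hom(V_1/t,t)$ is $\C_p(1)$. The cocycle is therefore $\chi$ times a coboundary, and $g=\pm1$ with a sign fixed by the conventions.

(c) After a finite extension of $\Q_p$, the group $H^3(\Omega^3)$ is spanned by classes supported at points of $Y_n$. On a quasi-compact neighbourhood of such a point, $c_H$ is the third exterior power of Faltings' extension for $Y_n^\tor$. Up to a universal constant, cup product with the latter is the edge isomorphism
\[H^3(Y_n^\tor,\Omega^3)\otimes\C_p\to H^6(Y^\tor_{n,\C_p},\Q_p(3))\otimes\C_p\]
of the Hodge--Tate spectral sequence. So the two traces differ by a non-zero scalar on each geometric component. Any two components, at any levels, have a common finite covering. Pullback multiplies both traces by the degree, so the scalars agree.
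\end{proof}

\section{Proof of the reciprocity law}\label{ERLsec}

\subsection{Supports}
Let $\Omega\subset\Fl$ be the quasi-compact open set of $W$ that contain a line $L\equiv L_0\bmod p^r$. For $W\in\Omega$, these lines form a closed polydisc in $\PP(W)$. Let $\cA$ be the sheaf on $\Omega$ of integral analytic sections of $\cS$ on these polydiscs. On $X_\Omega$ put $\cD_m=\mathcal Hom(\cA/p^m,\cO^+/p^m)$, and let $j:X_\Omega\to X$ be the inclusion. Restriction $\cK^{+\vee}\to\cA$ gives a map $j_!\cD_m\to\cK^+/p^m$.

\begin{lemma}\label{support}
After multiplying $\eta$ by a fixed power of $p$, its reduction modulo $p^m$ lifts to a class $\eta_m\in H^3_c(X,j_!\cD_m)$ for every $m$.
\end{lemma}
\begin{proof}
Take a point $W$ of $\Fl$ over a valued field, with $\mathrm{val}(p)=1$. Let $a_1\le a_2\le a_3$ be the valuations of the elementary divisors of $\tau'^n:W\to\tau'^nW$. Write vectors as $xf+w+ye$ with $w$ in the middle summands. The conditions $x=0$ and $y=0$ each cut out a subspace of $W$ of dimension at least $2$. So $0\le a_1\le a_2=n\le a_3\le2n$.

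We claim that $a_3-n\le a_1$. We may assume $a_1<n<a_3$. A primitive vector realizing $a_1$ has $\mathrm{val}(x)=a_1$. One realizing $a_3$ has $\mathrm{val}(x')\ge a_3$ and $\mathrm{val}(w')\ge a_3-n$, so $y'$ is a unit. These two vectors are orthogonal, and the claim follows.

As a representation of $\GL(W)$, the fibre of $\cK$ has highest weight $(\lambda_1,-\lambda_3-3,-\lambda_2-3)$. The rescaled $\tau'$ acts trivially on $\cS$ at $(L_0\subset W_0)$, where $(a_i)=(0,n,n)$. So, in bases adapted to the elementary divisors, $\tau'^n$ acts on the weight $\mu$ with valuation
\[\lambda_1n+\sum_i\mu_i(a_i-n)=\lambda_1a_1+(\lambda_1-\mu_1)(n-a_1)+\mu_3(a_3-n)\ \ge\ a_1+(\lambda_1-\mu_1)(n-a_1).\]
The inequality uses the claim, $\mu_3\ge-\lambda_2-3$ and $\lambda_1-\lambda_2\ge4$. In particular $U'$ preserves $\cK^+$. After scaling, $U'\eta=\alpha'\eta$ holds modulo $p^m$ for every $m$.

Take $n\ge2m+r$. If $a_1\ge m$, then $\tau'^n$ is zero modulo $p^m$. Otherwise $\tau'^nW$ contains a line $L\equiv L_0\bmod p^{r+m}$, and modulo $p^m$ the image of $\tau'^n$ lies in the direct summand $\cS_L^\vee\subset\cK^+$ where $\mu_1=\lambda_1$. Evaluation at $L$ lifts this summand to $\cD_m$. Modulo $p^m$, neither the summand nor its lift depends on the choice of such an $L$.

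So $\tau'^n$ factors through $j_!\cD_m$, equivariantly for $K\cap\tau'^nK\tau'^{-n}$. Taking the trace to level $K$ gives a lift of $U'^n\eta=\alpha'^n\eta$, and $\alpha'$ is a unit.
\end{proof}

Let $\Omega'\subset\widetilde\Fl$ be the polydisc of points congruent to $(W_0,t_0)$ modulo $p^r$. Let $Y_n^\circ\subset Y_n$ be the preimage of $X_\Omega$.

\begin{lemma}\label{meet}
For large $n$, we have $\tau^{-n}\Fl_H\cap(\Omega\times\PP(V_1))\subset\Omega'$. Thus $\iota_n(Y_n^\circ)$ lies above $\Omega'$.
\end{lemma}
\begin{proof}
Let $W\in\Fl_H$ lie in $\tau_G^n\Omega$. It contains a line $uL_0$, with $u\in N$ and $\tau^{-n}u\tau^n\equiv1\bmod p^r$. Since $W=E\cdot uL_0$, the point $(W,t)$ tends to $(W_0,t_0)$ uniformly as $n$ grows. The Lagrangian $u^{-1}W$ contains $L_0$ and is close to $W_0$. Among such Lagrangians, $\tau_G^{-1}$ contracts towards $W_0$. Hence $\tau^{-n}W=(\tau^{-n}u\tau^n)\,\tau^{-n}u^{-1}W$ is congruent to $W_0$ modulo $p^r$. Finally, $\tau_1^{-1}$ contracts towards $t_0$.
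\end{proof}

\subsection{An analytic resolution}
Consider the bundle with fibres $\tilde{\mathbf A}$ over the triples $(L,W,t)$ with $(W,t)\in\Omega'$ and $L\equiv L_0\bmod p^r$. Choose integral affine coordinates on it that vanish at $\tilde y_0$, and divide them by $p^{r-1}$. In the new coordinates $T_1,\dots,T_4$, the unit polydisc maps into $\Delta$. The group $\tilde K$ acts by integral affine maps whose translation part is divisible by $p$. So it preserves the completed divided power algebra in the $T_i$.

Let $\cC^\bullet$ be the relative de Rham complex of this algebra with values in $\tilde\cS$, pushed forward to $\Omega'$. The divided power Poincar\'e lemma gives an exact sequence of flat equivariant sheaves
\[0\to\tilde\cA\to\cC^0\to\dots\to\cC^4\to0,\qquad\tilde\cA=\cA\otimes(V_1/t)^{-k}\otimes\nu^3 .\]
Let $\delta:\cC^4\to\tilde\cA[4]$ be its class. An integral analytic section of $\sigma^*$ on $\Delta$ restricts to a section of $\cC^4$.

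\begin{lemma}\label{delta}
After multiplication by a fixed power of $p$, the composites
\[\cV^*\otimes\cO^+\xrightarrow{\tilde c}\tilde\cK^*[4]\to\tilde\cA[4]\qquad\text{and}\qquad\cV^*\otimes\cO^+\to\cC^4\xrightarrow{\delta}\tilde\cA[4]\]
agree modulo $p^m$ for every $m$.
\end{lemma}
\begin{proof}
By definition, $\tilde c$ followed by evaluation $\tilde\cK^*\to\tilde\cS$ is the class of the polynomial de Rham complex. This is an equality in $\Ext^4$ for the stabilizer of $(L,W,t)$. After multiplication by a power of $p$, it holds for lattices. Apply the exact functor that takes a lattice to the integral analytic sections of its bundle on the polydiscs in $\PP(W)$. Then map polynomial forms into $\cC^\bullet$.
\end{proof}

\subsection{The invariant section}
By Lemma \ref{stab}, there is an $H$-equivariant map $x:Hy_0\to\Fl_H$ with $x(y_0)=Ee$. For $y=(L\subset W')$, the Lagrangian $x(y)$ is complementary to $W=E\cdot L$. Put $x_1=x\cap V_1$.

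Consider the bundle with fibres $\tilde{\mathbf A}$ over $\{(L\subset W):W\in\Fl_H\}$. It maps birationally to $\tilde\cB$, with inverse given by $W=E\cdot L$. On it, $x$ is a rational section of the $\mathfrak n$-torsor of $E$-linear complements of $W$, and $z-x_1$ is a rational section of $\Hom(V_1/t,t)$. Differentiating along $\tilde{\mathbf A}$ gives $H$-invariant closed forms
\[dx\in\Omega^1\otimes\mathfrak n,\qquad d^3x\in\Omega^3\otimes\det\mathfrak n,\qquad d\log(z-x_1)\in\Omega^1.\]
A vector $b\in\mathsf B$ is an invariant section of $\tilde\cK^*\otimes\det\mathfrak n^{-1}$. Evaluating it at $L$ gives $b(L)\in\tilde\cS\otimes\det\mathfrak n^{-1}$. So
\begin{equation}\label{form}
f_b=b(L)\cdot d\log(z-x_1)\wedge d^3x
\end{equation}
is an $H$-invariant rational section of $\sigma^*$ on $\tilde\cB$. By invariance it is regular on the open orbit. Define $v_b\in\cV^*$ to be the $N$-invariant section with $v_b(\tilde y_0)=f_b(\tilde y_0)$.

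The unipotent radical of the stabilizer of $W$ in $H$ translates $x$ transitively, so $d^3x\ne0$. Hence $b\mapsto v_b$ is injective. Both spaces have dimension $\lambda_2-\lambda_3+1$ (see \S\ref{archsec}), so it is bijective.

Scale $b$ so that $f_b$ is integral on $\Delta$, and put $f_n=f_b\circ\tau^n$. This section is invariant under $\tau^{-n}H_n\tau^n$. Trivialize $\sigma^*$ by the action of $N$. Then $f_n$ is the power series $u\mapsto f_b(\tau^nu\tau^{-n})$, and $v_b$ is its constant term. Therefore
\begin{equation}\label{cong}
f_n\equiv v_b\pmod{p^n}\quad\text{on }\Delta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{ERL}]
Scale $\eta$ and $\Phi$ so that all the classes on $X$ and $X_1$ are integral, and so that the eigenvalue relations hold modulo every $p^m$. By Lemma \ref{meet}, $f_n$ defines a section of $\iota_n^*\cC^4$ on $Y_n^\circ$. For $m\ge n$ put
\[A_{n,m}=\int_{Y_n}\iota_n^*(\eta_m\boxtimes\cE(\Phi))\cup\delta(f_n)\ \in\Z/p^m .\]
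This is defined because $\eta_m$ is extended by zero from $X_\Omega$. We compute it in two ways.

First reduce modulo $p^n$. By (\ref{cong}), we may replace $f_n$ by $v_b$. By Lemma \ref{delta}, we may then replace $\delta$ by $\tilde c$, and so $\eta_m$ by $\eta$. By Lemma \ref{compare}(a), the integrand becomes a fixed multiple of $v_b(\iota_n^*(\HT(\eta)\boxtimes\Eis(\Phi)))$. The projection formula and the definition of $z_n$ give
\begin{equation}\label{first}
p^C\Big(\kappa_1A_{n,m}-\alpha^n\int_Xz(\Phi,v_b)\cup\HT(\eta)\Big)\equiv0\pmod{p^n},
\end{equation}
with $\kappa_1\ne0$. The constant $C$ is independent of $m$ and $n$, because the identities used hold on $X\times X_1$ before pulling back by $\iota_n$.

Now fix a large $n$. Translating by $\tau^n$, we use (\ref{form}) on $\tau^n\Delta$. The connecting maps of a de Rham resolution are multiplicative on closed forms. The form $dx$ has the primitive $x$, which trivializes the torsor of complements of $W$. So its class is the Hodge--Tate extension, and the class of $d^3x$ is $\pm c_H$. On $\tau^n\Delta$, the section $z-x_1$ is the standard generator times a function in $1+p\cO^+$. The logarithm of this function is a primitive of $d\log(z-x_1)$, so the class of that form is $\pm\theta$. By Lemma \ref{compare}(b),
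\[\delta(f_n)=\pm(b\circ\tau^n)\cup\log\chi\cup c_H\qquad\text{in }\sH^4(Y_n^\circ,\tilde\cA).\]
This holds modulo each $p^m$ after multiplication by a power of $p$ that depends only on $n$. The section $b$ is algebraic, so pairing it with $\eta_m$ is the same as pairing it with $\eta$. By Lemma \ref{compare}(c), lifts of $A_{n,m}$ to $\Z_p$ therefore converge to $\kappa_2\alpha^nP(\eta,\Phi,b)$ as $m\to\infty$. Here $\kappa_2\ne0$ is independent of $n$.

Insert this limit in (\ref{first}), divide by the unit $\alpha^n$, and let $n\to\infty$.
\end{proof}

\section{The archimedean test vector}\label{archsec}

We prove Proposition \ref{arch}. Identify the maximal compact subgroup of $\mathrm{Sp}_6(\R)$ with $\mathrm U(3)$, so that $\mathrm{SO}(2)^3\subset H(\R)$ is the diagonal torus. Choose signs so that $\xi_\infty$ has weight $-k$. Then $\mathfrak p=\Sym^2\C^3\oplus\Sym^2(\C^3)^\vee$, and the first summand is the antiholomorphic tangent space. For the standard basis $v_i$ of $\C^3$, the part of $\mathfrak p$ in $\mathrm{Lie}\,H$ has basis $X_i^+=v_i^2$ and $X_i^-=(v_i^\vee)^2$.

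Let $\pi\subset\Pi_\infty$ be the Harish-Chandra module for $\mathrm{Sp}_6(\R)$ with minimal $K$-type $\mu=(\lambda_1+4,-\lambda_3-2,-\lambda_2-2)$. An element of $H(\R)$ of negative similitude exchanges it with the other constituent. So it suffices to study forms on $\pi\otimes\cI_\infty$.

On the plane $\PP^2$ of hyperplanes $A=\ker l\subset\C^3$, put
\[\cN=(\Sym^2\C^3/\Sym^2A)\oplus\Sym^2A^\vee,\qquad\cT=(\C^3/A)^{\lambda_1+4}\otimes S_{(-\lambda_3-2,-\lambda_2-2)}A .\]
A discrete series is the local cohomology along a closed orbit in the flag variety \cite{HMSW87}. Filtering by the order of the pole gives
\[\mathrm{gr}\,\pi=\bigoplus_{n\ge0}H^0(\PP^2,\Sym^n\cN\otimes\cT),\]
where $\mathfrak p$ acts through $\mathfrak p\to\cN$ and the term $n=0$ is $\mu$. All irreducible constituents of these bundles are dominant, so their higher cohomology vanishes.

\begin{lemma}\label{weightspace}
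The map $b\mapsto\varphi_{b,\infty}$ is an isomorphism from $\mathsf B$ onto the $(k,0,0)$-weight space of $\mu$.
\end{lemma}
\begin{proof}
The space $\mathsf B$ is the $(k-2,-2,-2)$-weight space of the representation $\cK^\vee$ of highest weight $(\lambda_1,-\lambda_3-3,-\lambda_2-3)$. After permuting the weight, its Gelfand--Tsetlin patterns have middle row $(-4-j,j)$ with $-\lambda_2-3\le j\le-\lambda_3-3$. So $\dim\mathsf B=\lambda_2-\lambda_3+1=\mathrm{rank}\,\cT$. A weight space of $\mu=H^0(\cT)$ has at most this dimension, as the torus has a dense orbit in $\PP^2$.

The vector $\varphi_{b,\infty}$ is the projection of $(X_1^+\wedge X_2^+\wedge X_3^+)\otimes b$ to $\mu$, which is the Cartan product of $(4,1,1)$ and $\cK^\vee$. The component of the first factor in $(4,1,1)=H^0(\det(\Sym^2\C^3/\Sym^2A))$ is a non-zero multiple of $l_1l_2l_3$. Cartan products of non-zero vectors are non-zero, so the map is injective.
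\end{proof}

\begin{lemma}\label{koszul}
Let $\mathfrak p_\epsilon$ be spanned by $X_1^\epsilon,X_2^\pm,X_3^\pm$. The $(w,0,0)$-weight space of $\pi/\mathfrak p_\epsilon\pi$ is spanned by vectors of $\mu$ if $(\epsilon,w)=(+,k)$. It is zero if $(\epsilon,w)=(-,k-2)$ or $(-,-k)$.
\end{lemma}
\begin{proof}
It suffices to prove this for $\mathrm{gr}\,\pi$. The graded quotient is the degree zero hypercohomology of the Koszul complex $\bigwedge^\bullet\mathfrak p_\epsilon\otimes\Sym\,\cN\otimes\cT$ on $\PP^2$.

Where $l_1l_2l_3\ne0$, the six vectors $X_i^\pm$ form a basis of $\cN$. The complex is then quasi-isomorphic to $\C[X_1^{-\epsilon}]\otimes\cT$. The scalars of $\mathrm U(3)$ act on its degree $n$ part with weight $k-2\epsilon n$. This equals $w$ only when $(\epsilon,w)=(+,k)$ and $n=0$. It remains to show that local cohomology along the vertices and open edges of $l_1l_2l_3=0$ does not contain the weight $(w,0,0)$.

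For such a stratum, order the indices as $(i,j,m)$ so that $l_i\ne0$, $l_m=0$ and $j\ne1$. This is always possible. On the chart $l_i\ne0$, a basis of $\cN$ is
\[X_i^+,\ X_j^-,\ X_m^-,\ v_iv_j,\ v_iv_m,\ v_j^\vee v_m^\vee .\]
Cancel from the Koszul complex those basis vectors that lie in $\mathfrak p_\epsilon$. Measure weights by the cocharacter with coordinates $(1,1,-1)$ in the positions $(i,j,m)$.
\begin{itemize}
\item The remaining polynomial generators have weight at least $0$, because $X_j^-$ has been cancelled.
\item The remaining exterior generators lie among $X_i^-,X_j^+,X_m^+$ and contribute at least $-4$.
\item The fibre of $\cT$ at the origin of the chart has weights at least $\lambda_1+4-\lambda_2+\lambda_3\ge k+4$.
\item The coordinate $l_j/l_i$ has weight $0$. Local cohomology involves only negative powers of $l_m/l_i$, which have weight at least $2$.
\end{itemize}
So every weight is at least $k+2>|w|$.
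\end{proof}

\begin{proof}[Proof of Proposition \ref{arch}]
The module $\cI_\infty$ has three composition factors. One submodule is generated by $\xi_\infty$, which has weight $-k$ and is killed by $X_1^+$. A second submodule is generated by a vector of weight $k$ killed by $X_1^-$. The quotient by their sum is generated by a vector of weight $2-k$ killed by $X_1^-$. Suppose an invariant form kills every $\varphi_{b,\infty}\otimes\xi_\infty$. By Lemma \ref{weightspace} and the three cases of Lemma \ref{koszul}, it kills the tensor product of $\pi$ with each factor in turn. So it is zero.
\end{proof}

\section{The ordinary test vector}\label{psec}

\subsection{Fourier coefficients on the big cell}
We pass through a Fourier--Jacobi coefficient, as in \cite{GRS03}.

\begin{proof}[Proof of Proposition \ref{bigcell}]
Write the roots of $G$ as $\pm\epsilon_i\pm\epsilon_j$ and $\pm2\epsilon_i$. Up to conjugation by $R(\Q)$, which preserves $O_R$, the character $\psi_F$ is $\psi(u_{\epsilon_1-\epsilon_2}+u_{2\epsilon_2}-d\,u_{2\epsilon_3})$. Write $\Lambda_d$ for its coefficient. Suppose that $\Lambda_d$ kills $\Pi(O_R)$ for all $d>0$, but that $\Lambda_{d_0}\ne0$ for some $d_0>0$.

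Let $N'$ be generated by the positive root groups other than that of $2\epsilon_3$. It is normalized by the $\SL_2$ of that root, and it has a Heisenberg quotient with roots $\epsilon_2\pm\epsilon_3$ and $2\epsilon_2$. Let $\omega_\psi$ be the Weil representation and $\Theta_\varrho$ the theta series of $\varrho\in\omega_\psi$. Put
\[J(\phi,\varrho)(g)=\int_{N'(\Q)\backslash N'(\A)}\phi(ug)\,\psi^{-1}(u_{\epsilon_1-\epsilon_2})\,\overline{\Theta_\varrho(ug)}\,du,\qquad g\in\Mp_2(\A).\]
This is square integrable, because $\phi$ is bounded. Unfolding $\Theta_\varrho$ shows that its Fourier coefficient of index $-d$ at $g=1$ is
\[\int_\A\Lambda_d(u_{\epsilon_2-\epsilon_3}(y)\phi)\,\overline{\varrho(y)}\,dy .\]

Convolve $J$ on the right with a Schwartz function on the real root group of $2\epsilon_3$. Choose this function so that it kills the coefficients of index $\ge0$ but not that of index $-d_0$. Call the result $J'$. Then $J'$ is not identically zero. If $\phi\in\Pi(O_R)$, all Fourier coefficients of $J'(\phi,\varrho)$ vanish at each $g\in\Mp_2(\A_f^p)$. By weak approximation, $J'(\phi,\varrho)=0$.

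Fix data away from $p$ for which $J'\ne0$. We obtain a non-zero $\Mp_2(\Q_p)$-map from the twisted $N'$-coinvariants of $\Pi_p\otimes\overline\omega_\psi$ to a unitary representation. Realize $\Pi_p$ on the full flag variety and filter it by the orbits of $N'\rtimes\SL_2$. The map kills the piece on the open orbit, because the $\SL_2$-translates of the big cell cover that orbit.

The orbits are indexed by the signed permutations $(y_1,y_2,y_3)$ of $(3,2,1)$ with $y_3>0$. The stabilizer contains the root groups that are negative on $y$. The groups of $\epsilon_1-\epsilon_2$ and $2\epsilon_2$ act through non-trivial characters, so the coinvariants vanish unless $y_1>y_2>0$. The only non-open orbits left are $(3,1,2)$ and $(2,1,3)$.

For these two, the stabilizer has Lagrangian image in the Heisenberg group and meets $\SL_2$ in a Borel subgroup. The coinvariants of $\omega_\psi$ under a Lagrangian form a line, on which the torus acts with exponent $\pm\frac12$. All the modulus characters involved have integral exponent on this torus. So each of the two pieces gives a principal series of $\Mp_2(\Q_p)$ attached to $\chi_i^{\pm1}|\cdot|^s$, with $s\in\frac12+\Z$. Here $\chi_i(p)$ is a Satake parameter of the standard representation.

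By (H2), $\chi_i$ is unitary and $\chi_i(p)$ has $p$-adic valuation $\pm(\lambda_i+4-i)\ne0$. In particular $\chi_i^2\ne1$. Such a principal series is irreducible \cite{Gel76} and not Hermitian. It has no non-zero map to a unitary representation, which is a contradiction.
\end{proof}

\subsection{The period on the open orbit}
Let $B_H\subset H$ be the stabilizer of $\Q e_1$, and let $N_F\subset\SL_{2,F}$ be the stabilizer of $e-e_1$. By the unfolding in \cite{GG09} and \cite[\S2.3]{PS18}, $I(\phi,\xi)$ is the integral of $\xi(h)I_0(h\phi)$ over $B_H(\A)\backslash H(\A)$, where
\begin{equation}\label{unfold}
I_0(\phi)=\int_{N_F(\A)\backslash\SL_2(\A_F)}\int_{\A^\times}\Lambda_F(a(s)g\phi)\,\chi_0(s)|s|^{k/2-3}\,d^\times s\,dg
\end{equation}
and $\chi_0$ has finite order. Use the Iwasawa decomposition, with torus element $\mathrm{diag}(l^{-1},l)$, and put $s'=s/\mathrm N(l)$. As $\phi$ is smooth and cuspidal, the coefficient is bounded by a Schwartz function of $(s',l)$. The remaining factor is $|s'|^{k/2-3}|\mathrm N(l)|^{k/2-1}$. So (\ref{unfold}) converges absolutely for $k\ge9$.

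\begin{proof}[Proof of Proposition \ref{openorbit}]
Suppose that $I$ kills all vectors supported in $H(\Q_p)\tilde y_0$. We show that $\Lambda_F$ kills $\Pi(O_R)$.

\emph{Step 1: $I_0$ kills $\Pi(H(\Q_p)y_0)$.} Fix the data away from $p$. By Frobenius reciprocity, the restriction of $I$ to this orbit is a form on $\rho\otimes\cI_p$ that is invariant under $a(\Q_p^\times)$. This torus is central in the Levi subgroup of $y_0$ and preserves volume on the tangent space. So it acts on the fibre by a unitary character. By assumption, the form factors through the fibres of $\cI_p$ at the two fixed points of $\PP(V_1)$. There the torus acts with exponents $\pm(k/2-1)\ne0$. So the form is zero. As $\xi$ is now arbitrary, the claim follows.

\emph{Step 2: extension to a larger open set.} The flags with $L\not\subset e_1^\perp$ are
\[u\cdot(\Q f_1\subset\Q f_1\oplus W''),\qquad u\in U_{\rm Kl},\quad W''\subset V'\text{ Lagrangian}.\]
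Let $O^\sharp$ be the open set where also $V'=W''\oplus\sqrt d\,W''$. It is stable under $U_{\rm Kl}$ and $B_H$. We claim that $I_0$ kills $\Pi(O^\sharp)$.

The group $B_H$ contains the centre of $U_{\rm Kl}$ and is transitive on the allowed $W''$. Modulo that centre and $Z$, the stabilizer of $W''$ is $\GL(W'')$. It acts $F$-linearly on $V'$, fixes $f_1$, and multiplies $e_1$ by the determinant. So the orbits in $O^\sharp$ are those of $\GL(W'')$ on $V'$, that is, on pairs of vectors in $W''$. The pairs of rank two form one open orbit. It lies in $Hy_0$, so Step 1 applies to it. By \cite[Theorem 6.9]{BZ76}, it suffices to show that no orbit of lower rank carries a distribution with the equivariance of $I_0$.

In rank zero the stabilizer contains $\GL(W'')$, and $\rho$ has no one-dimensional quotient. In rank one it contains a mirabolic subgroup. A distribution then gives a form on the Jacquet module of $\rho$, where the torus $\mathrm{diag}(1,s)$ has exponent $\pm\frac12$. This torus acts with determinant $s^3$ on the tangent space of $\cB$ and with determinant $s^2$ on that of the orbit. So half-densities on $\cB$ differ from densities on the orbit by an exponent $\pm\frac12$. On the other hand, $I_0$ transforms with exponent $\pm(k/2-1)$. Since $k/2-1>1$, there is no such distribution.

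\emph{Step 3: Fourier inversion.} Let $\phi\in\Pi(O^\sharp)$. Replacing $\phi$ by $u(w)\phi$, with $w\in V'\otimes\A$, multiplies the integrand of (\ref{unfold}) by $\psi(\langle w,g^{-1}(e-e_1)\rangle)$. The map $g\mapsto g^{-1}(e-e_1)$ is injective on $N_F(\A)\backslash\SL_2(\A_F)$. A finite measure with zero Fourier transform is zero, so by Step 2 the inner integral vanishes. Translation by a symmetric map with trivial component at $p$ multiplies the inner integrand by $\psi(sq)$. The same argument gives
\begin{equation}\label{mellin}
\int_{\Q_p^\times}\Lambda_F(a(s)\phi)\,\chi_0(s)|s|^{k/2-3}\,d^\times s=0\qquad\text{for all }\phi\in\Pi(O^\sharp).
\end{equation}

Fix $\phi^p$ and identify $O_R$ with $U_R(\Q_p)$. On sections supported there, $\Lambda_F$ is integration against $\psi_F^{-1}$ followed by a linear form $\beta$ on $\rho$. The set $O_R\cap O^\sharp$ is given by $q\ne0$. Suppose $\beta\ne0$. Take for $\phi_p$ the product of $h(q)$, for any $h\in C_c^\infty(\Q_p^\times)$, with a suitable fixed function of the other coordinates. Then
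\[\Lambda_F(a(s)\phi)=\chi'(s)|s|^3\,\hat h(s)\]
with $\chi'$ unitary, since $a(s)$ has modulus $|s|^6$ on $U_R$. So (\ref{mellin}) is Tate's zeta integral of $\hat h$ at $k/2$. The local gamma factor there is finite and non-zero. By the functional equation, the zeta integral of every $h\in C_c^\infty(\Q_p^\times)$ at $1-k/2$ would vanish, which is false. Thus $\beta=0$ for every $\phi^p$, and $\Lambda_F$ kills $\Pi(O_R)$.
\end{proof}

\end{document}
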